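\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\LL}{\mathbf L}
\newcommand{\TT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\Res}{Res}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
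\title{Low-lying zeros of $L$-functions on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-level density of zeros in a harmonically weighted
family of cusp forms on $\GL_n$, $n\ge3$, whose conductor is a fixed
multiple of a large prime $q$. With no unproved hypothesis, we confirm the
Katz--Sarnak prediction for test functions whose Fourier transform is
supported in $(-\theta_n,\theta_n)$, where
$\theta_n=2n^2/(2n-1)>n+\frac12$. On average over $q$ the range extends to
$(-n-1,n+1)$. Hence arbitrarily large supports can be reached
unconditionally.
\end{abstract}
\maketitle

\section{introduction}\label{intro}
Let $n\ge3$, let $\ell$ be a prime, and fix a unitary supercuspidal
representation $\sigma$ of $\GL_n(\Q_\ell)$ whose central character
satisfies $\omega_\sigma(-1)=-1$. (For odd $\ell$, a depth zero
representation attached to a faithful character of
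$\mathbb F_{\ell^n}^\times$ will do.) For a prime $q\ne\ell$, let $\F_q$ be
the set of cuspidal automorphic representations $\pi$ of $\GL_n$ over $\Q$,
with central character of finite order, such that $\pi_\infty$ is
spherical, $\pi_\ell$ is an unramified twist of $\sigma$, $\pi_q$ has
conductor $q$, and all other components are unramified. We give $\F_q$ the
harmonic weights of the Kuznetsov formula,
\begin{equation}\label{weights}
w(\pi)=c_q\frac{h(\pi_\infty)}{L(1,\pi,\Ad)},
\qquad\sum_{\pi\in\F_q}w(\pi)=1,
\end{equation}
where $h\ge0$ is any fixed spectral weight of the form \eqref{h} below and
$c_q$ is a normalizing constant.

Let $\phi(x)=\int_\R\widehat\phi(u)e^{2\pi iux}\,du$, with
$\widehat\phi\in C_c^\infty(\R)$ real and even. For $Q\le q\le2Q$, the
\emph{one-level density} of $\pi\in\F_q$ is
\[
D(\pi,\phi)=\sum_\gamma\phi\!\left(\gamma\frac{\log Q}{2\pi}\right),
\]
where $\frac12+i\gamma$ runs through the zeros of the completed standard
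$L$-function of $\pi$, with multiplicity. Since $\phi$ is entire, this
makes sense whether or not the $\gamma$ are real. The family has unitary
symmetry, so the density conjecture of Katz and Sarnak \cite{KS} predicts
that the mean of $D(\pi,\phi)$ tends to $\int_\R\phi(x)\,dx$.

Progress on this conjecture is measured by the support allowed for
$\widehat\phi$. As far as we know, the widest support obtained for any
family over a number field is $|u|<2+\frac{50}{1093}$ unconditionally
\cite{DPR}, and $|u|<4$ under the Generalized Riemann Hypothesis (GRH)
\cite{BCL}. In particular, it has been open whether there are families for
which the prediction holds with arbitrarily large support. We show that
there are, and that GRH is not needed.

\begin{theorem}\label{main}
Suppose that $\widehat\phi$ is supported in $[-\theta,\theta]$. Let $Q$ be
large, and let $\QQ$ be the set of primes in $[Q,2Q]$.
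\begin{enumerate}
\item If $\theta<\theta_n=\frac{2n^2}{2n-1}$, then for every $q\in\QQ$,
\[
\sum_{\pi\in\F_q}w(\pi)D(\pi,\phi)
=\int_\R\phi(x)\,dx+O\!\left(\frac1{\log Q}\right).
\]
\item If $\theta<n+1$, then
\[
\frac1{\#\QQ}\sum_{q\in\QQ}\sum_{\pi\in\F_q}w(\pi)D(\pi,\phi)
=\int_\R\phi(x)\,dx+O\!\left(\frac1{\log Q}\right).
\]
\end{enumerate}
\end{theorem}

Thus the prediction holds for any given $\phi$ in all sufficiently large
ranks. Both parts pass the unconditional record for $n=3$, and the
conditional one for $n\ge4$. The error terms are due to the conductor and
the $\Gamma$-factors. The primes contribute $O(Q^{-\eta})$ for some
$\eta>0$, and for $\theta<n$ they contribute nothing at all. We do not
prove the conjecture for fixed $n$ and unrestricted support, and the proof
uses both the weights and the condition at $\ell$.

The method is as follows. The weights \eqref{weights} describe the spectral
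decomposition of a Poincar\'e series, which is cuspidal by the choice of
$\sigma$. We do not expand its inner products into Kloosterman sums.
Instead we first sum over the mirabolic subgroup, which preserves
$L^2$-norms. What is left is a sum over pairs of vectors that are congruent
modulo $q$ (see \eqref{geom}). The $m$th Dirichlet coefficient involves
only vectors of length $O(m^{1/n})$, so there are no off-diagonal terms
until $m$ is of size $q^n$, the size of the family. This gives the range
$\theta<n$. To go further we estimate the off-diagonal terms against
bilinear forms, and bring the sum over primes into bilinear shape using
Heath-Brown's identity \cite{HB} and the functional equation.

We turn to earlier work. For Dirichlet characters to a prime modulus,
Hughes and Rudnick \cite{HR} reached the support $[-2,2]$. Drappeau, Pratt
and Radziwi\l\l\ \cite{DPR} went beyond it by averaging over the modulus,
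also by way of a combinatorial decomposition of the primes. For holomorphic
newforms of large level, Iwaniec, Luo and Sarnak \cite{ILS} obtained
$(-\frac32,\frac32)$, and $(-2,2)$ under GRH. The unconditional range was
brought closer to $2$ in \cite{DFS,CDFMS}, and the result of Baluyot,
Chandee and Li \cite{BCL} quoted above includes an average over the level.
In higher rank the prediction has been verified for short supports; see
\cite{GK,ST,MT,Jana}. Our argument in the range $\theta<n$ is close to
Blomer's treatment \cite{Blo} of the Kuznetsov formula on $\GL_n$, where
Kloosterman terms are removed by comparing the size of their moduli with
the level. At the prime $q$ we use the local computation of Booker,
Krishnamurthy and Lee \cite[\S3]{BKL}: a congruence condition on the bottom
row reduces an integral of the essential Whittaker function to its values
on the torus, which are Schur polynomials \cite{Mat,Miy}. This allows one
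function, independent of $q$, to represent a given Dirichlet polynomial at
every level, ramified terms included.

Finally, we record the usual application to central values.

\begin{corollary}
Assume GRH for $L(s,\pi)$, for all $q$ and all $\pi\in\F_q$. Then the
$\pi\in\F_q$ with $L(\frac12,\pi)\ne0$ have total weight at least
$1-\frac{2n-1}{2n^2}-o(1)$ as $q\to\infty$, and at least
$\frac n{n+1}-o(1)$ on average over $q\in\QQ$.
\end{corollary}
\begin{proof}
Take $\widehat\phi=g*g$, where $g$ is real, even, smooth and supported in
$[-\frac\theta2,\frac\theta2]$. Then $\phi\ge0$ on $\R$, so
$\phi(0)\ord_{s=1/2}L(s,\pi)\le D(\pi,\phi)$. As $g$ approaches the
indicator function of the interval, $\phi(0)^{-1}\int_\R\phi$ tends to
$1/\theta$.
\end{proof}

\section{preliminaries}\label{prelim}
Put $G=\GL_n$. Let $U$ be the group of upper triangular unipotent matrices,
and let $P$ be the mirabolic subgroup, i.e.\ the stabilizer of the row
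vector $e=(0,\ldots,0,1)$. Set $K_p=G(\Z_p)$ and
\[
K_1(q)=\{k\in K_q:ek\equiv e\bmod q\}.
\]
Let $\A$ be the ad\`ele ring of $\Q$ and $\psi$ the standard character of
$\A/\Q$, and write $\psi(u)=\psi(\sum_iu_{i,i+1})$ for $u\in U(\A)$. Let
$Z_+$ be the group of positive real scalars. We identify
$Z_+\backslash G(\A)$ with $G^1=\{g\in G(\A):|\det g|=1\}$, and put
\[
X=G(\Q)\backslash G^1,\qquad Y=P(\Q)\backslash G^1.
\]
Global measures are products of local Haar measures, with
$\vol K_p=\vol U(\Z_p)=1$ and Lebesgue measure on $U(\R)$. The set
$\mathcal D$ of $u\in U(\R)\times\prod_pU(\Z_p)$ whose real entries above
the diagonal lie in $[0,1)$ is a fundamental domain for
$U(\Q)\backslash U(\A)$, of volume $1$. Throughout, $q$ is a large prime.
Implied constants may depend on $n$, $\ell$, $\sigma$, $\phi$, $\theta$,
$\varepsilon$ and the functions $f_\infty$ and $f_\ell$ chosen below.

Let $\pi\in\F_q$. Then $L(s,\pi_\ell)=1$, and for $p\ne\ell$ we write
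\[
L(s,\pi_p)=\prod_{i=1}^n(1-\alpha_{p,i}p^{-s})^{-1},
\]
with $\alpha_{q,n}=0$. We have $|\alpha_{p,i}|\le p^{1/2}$ \cite{JS,RS}.
The vectors in $\pi_p$ fixed by $K_p$, or by $K_1(q)$ when $p=q$, form a
line \cite{JPSS}. Let $W_p$ be the corresponding Whittaker function with
$W_p(1)=1$. For a non-increasing $\lambda\in\Z^n$, put
$p^\lambda=\diag(p^{\lambda_1},\ldots,p^{\lambda_n})$ and
$|\lambda|=\sum_i\lambda_i$, and let $s_\lambda$ be the Schur (Laurent)
polynomial. Then
\begin{equation}\label{schur}
W_p(p^\lambda)=\delta(p^\lambda)^{\frac12}s_\lambda(\alpha_p),
\end{equation}
where $\delta$ is the modulus character of the Borel subgroup. This holds
for all such $\lambda$ if $p\ne q$ \cite{Shi}, and for those with
$\lambda_n=0$ if $p=q$ \cite{Mat,Miy}.

At infinity we have $L(s,\pi_\infty)=\prod_j\Gamma_\R(s+\mu_j)$ with
$|\Re\mu_j|\le\frac12-\frac1{n^2+1}$ \cite{LRS}. Put
$\cc(\pi)=2+\max_j|\mu_j|$, so that
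$\frac{L'}L(\frac12+it,\pi_\infty)\ll\log(\cc(\pi)+|t|)$. Let $a_\pi(m)$
and $\Lambda_\pi(m)$ be the Dirichlet coefficients of $L(s,\pi)$ and
$-\frac{L'}L(s,\pi)$. The conductor of $\pi$ is a fixed multiple of $q$, so
the explicit formula \cite[Proposition~2.1]{RS} gives
\begin{equation}\label{explicit}
D(\pi,\phi)=\widehat\phi(0)
-\frac2{\log Q}\Re\sum_{m\ge1}\frac{\Lambda_\pi(m)}{\sqrt m}
\widehat\phi\!\left(\frac{\log m}{\log Q}\right)
+O\!\left(\frac{\log\cc(\pi)}{\log Q}\right).
\end{equation}
For an integer $j\ge1$, the functional equation and Stirling's formula give
the bound $L(-j+it,\pi)\ll_j(q\,\cc(\pi)^n(1+|t|)^n)^{j+1}$. Since
$L(s,\pi)$ is entire, Mellin inversion shows that for smooth $g$ supported
in $[\frac12,2]$,
\begin{equation}\label{smooth}
\sum_{k\ge1}a_\pi(k)g(k/K)\ll_j
K^{-j}\bigl(q\,\cc(\pi)^n\bigr)^{j+1}
\max_{i\le n(j+1)+2}\|g^{(i)}\|_\infty.
\end{equation}

It is convenient to treat Dirichlet coefficients as polynomials in the
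parameters. Let
\[
\HH=\bigotimes_{p\ne\ell}\C[x_{p,1}^{\pm1},\ldots,x_{p,n}^{\pm1}]^{S_n},
\]
and let $\HH^+$ be the subalgebra of polynomials. We view elements of $\HH$
as class functions on a product of compact unitary groups of rank $n$, one
for each $p\ne\ell$. Haar probability measure defines an inner product on
$\HH$, and complex conjugation defines an involution $a\mapsto a^*$. An
orthonormal basis is given by $s_\lambda=\prod_ps_{\lambda_p}(x_p)$, where
$\lambda=(\lambda_p)_{p\ne\ell}$ and almost all $\lambda_p$ vanish. We call
$m(\lambda)=\prod_pp^{|\lambda_p|}$ the \emph{index} of $s_\lambda$. An
element of $\HH^+$ is \emph{homogeneous of index $m$} if it involves only
basis elements of index $m$, and it has \emph{length at most $A$} if it
involves only those of index at most $A$.

Define $\TT(m),\boldsymbol\Lambda(m)\in\HH^+$ by the formal identities
\[
\LL(s)=\prod_{p\ne\ell}\prod_{i=1}^n(1-x_{p,i}p^{-s})^{-1}
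=\sum_m\frac{\TT(m)}{m^s},\qquad
-\frac{\LL'}{\LL}(s)=\sum_m\frac{\boldsymbol\Lambda(m)}{m^s}.
\]
They are homogeneous of index $m$. For $r\in\Q^\times$ with
$\ord_\ell r=0$, put $\mathbf E(r)=\prod_p(x_{p,1}\cdots x_{p,n})^{\ord_pr}$;
this is a basis element of index $|r|^n$.

If $a\in\HH^+$, or if $a\in\HH$ does not involve $x_q$, we may substitute
$\alpha_p$ for $x_p$ to obtain a number $a(\pi)$. For instance,
$\TT(m)(\pi)=a_\pi(m)$ and $\boldsymbol\Lambda(m)(\pi)=\Lambda_\pi(m)$. If
$a$ does not involve $x_q$ then $a^*(\pi)=\overline{a(\pi)}$, because $\pi$
is unitary.

\subsection{Poincar\'e series}\label{poincare}
Fix a smooth function $f_\infty$ on $G(\R)$, of compact support modulo
$Z_+U(\R)$ and of norm $1$ on $Z_+U(\R)\backslash G(\R)$, such that
$f_\infty(zugk)=\psi(u)f_\infty(g)$ for $z\in Z_+$, $u\in U(\R)$ and
$k\in\mathrm O(n)$. If $W_\infty$ is a spherical Whittaker function of
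$\pi_\infty$, we set
\begin{equation}\label{h}
h(\pi_\infty)=
\biggl|\int\limits_{Z_+U(\R)\backslash G(\R)}W_\infty\overline{f_\infty}\biggr|^2
\bigg/\int\limits_{U(\R)\backslash P(\R)}|W_\infty|^2.
\end{equation}

Let $G^0=\{g\in G(\Q_\ell):|\det g|_\ell=1\}$. Whittaker functions of
$\sigma$ have compact support modulo $U(\Q_\ell)$ and the center \cite{CS}.
Choose one, $W_\sigma$, such that $f_\ell=W_\sigma\one_{G^0}$ has norm $1$
on $U(\Q_\ell)\backslash G(\Q_\ell)$. For $p\ne\ell$ and non-increasing
$\lambda\in\Z^n$, let $f_p^\lambda$ be the function supported on
$U(\Q_p)p^\lambda K_p$ with
$f_p^\lambda(up^\lambda k)=\psi(u)\delta(p^\lambda)^{1/2}$. For fixed $p$
these functions are orthonormal. To $a=\sum_\lambda a_\lambda s_\lambda\in\HH$
we attach
\[
f_a=f_\infty f_\ell\sum_\lambda\overline{a_\lambda}
\prod_{p\ne\ell}f_p^{\lambda_p},
\qquad
F_a(g)=\sum_{\gamma\in U(\Q)\backslash P(\Q)}f_a(\gamma g).
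\]
Neither function depends on $q$.

\begin{lemma}\label{parseval}
For $a,c\in\HH$ we have $\int_YF_c\overline{F_a}=\langle a,c\rangle$.
\end{lemma}
\begin{proof}
We first recall why
\begin{equation}\label{whit}
\int_{\mathcal D}F_c(ug)\overline{\psi(u)}\,du=f_c(g)
\end{equation}
(cf.\ \cite[\S6]{CPS}). Take the representatives $\gamma$ in
$\GL_{n-1}(\Q)$. As a function of the last column $x$ of $u$, the term
$\gamma$ transforms by $\psi$ of the product of the last row of $\gamma$
with $x$. Integrating over $x$ therefore leaves only those $\gamma$ in the
mirabolic subgroup of $\GL_{n-1}$. Repeating this with the other columns
leaves only $\gamma=1$. Unfolding $F_a$ and using \eqref{whit}, we get
$\int_YF_c\overline{F_a}=\int_{U(\A)\backslash G^1}f_c\overline{f_a}
=\langle a,c\rangle$.
\end{proof}

The map $\gamma\mapsto e\gamma$ identifies $P(\Q)\backslash G(\Q)$ with
$\Q^n\setminus\{0\}$, and we write $F_a(v,g)=F_a(\gamma g)$ when
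$v=e\gamma$. The level enters through the Poincar\'e series
\begin{equation}\label{Phi}
\Phi_a(g)=\sum_{v\in\Q^n\setminus\{0\}}F_a(v,g)\,\one[vg_q\equiv e\bmod q].
\end{equation}
This is a smooth function of compact support on $X$. Let $\pr_\pi$ denote
the orthogonal projection of $L^2(X)$ onto $\pi$. For the moment we
\emph{define}
\[
w(\pi)=\frac{\|\pr_\pi\Phi_1\|^2}{\vol K_1(q)},\qquad
\E_q(a)=\sum_{\pi\in\F_q}w(\pi)a(\pi)\quad\text{for }a\in\HH^+.
\]
The next lemma and Corollary~\ref{mass} show that this agrees with
\eqref{weights}.

\begin{lemma}\label{spectral}
Let $a,b\in\HH^+$, and assume that $b$ does not involve $x_q$. Then
\[
\langle\Phi_{b^*},\Phi_a\rangle=\vol K_1(q)\cdot\E_q(ab).
\]
Moreover, $w(\pi)=c_qh(\pi_\infty)/L(1,\pi,\Ad)$ for $\pi\in\F_q$, where
$c_q>0$ is independent of $\pi$.
\end{lemma}
\begin{proof}
Let $c$ be one of $a$, $b^*$ and $1$. Let $U'$ be the unipotent radical of
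a proper parabolic subgroup of $G$, and let $g\in G^1$. As $\sigma$ is
supercuspidal, the average of $W_\sigma$ under right translation by some
compact open subgroup of $g_\ell^{-1}U'(\Q_\ell)g_\ell$ is zero. That
subgroup lies in $G^0$, so the same holds for $f_\ell$ and for $\Phi_c$.
These translations do not change the constant term
$\int_{U'(\Q)\backslash U'(\A)}\Phi_c(ug)\,du$, which must therefore
vanish. Thus $\Phi_c$ is cuspidal.

The function $\Phi_c$ is right invariant under $\mathrm O(n)$, $K_1(q)$ and
$K_p$ for $p\nmid\ell q$. Let $\xi$ be a factorizable vector with the same
invariance in a cuspidal representation $\pi$, with Whittaker function
$\prod_vW_v$. Unfolding expresses $\langle\xi,\Phi_c\rangle$ as a product
of local integrals. The one at $\ell$ is
$\int_{U(\Q_\ell)\backslash G^0}W_\ell\overline{W_\sigma}$, a value of a
$G^0$-invariant pairing between $\pi_\ell$ and $\sigma$. It vanishes unless
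their restrictions to $G^0$ share a constituent, that is, unless $\pi_\ell$
is an unramified twist of $\sigma$. In that case the central character of
$\pi_q$ takes the value $-1$ at $-1$, by the product formula. Hence $\pi_q$
is ramified, and $\pi\in\F_q$.

Normalize $W_p(1)=1$ for $p\ne\ell$. For $p\nmid\ell q$, \eqref{schur}
gives $\int W_p\overline{f_p^\lambda}=s_\lambda(\alpha_p)$. At $q$ we argue
as in \cite[\S3]{BKL}. For $k\in K_q$, the congruence
$eq^\lambda k\equiv e\bmod q$ holds exactly when $\lambda_n=0$ and
$k\in K_1(q)$. Since $s_\lambda(\alpha_q)=0$ for $\lambda_n>0$, we obtain
\[
\int\limits_{U(\Q_q)\backslash G(\Q_q)}W_q(g)\overline{f_q^\lambda(g)}\,
\one[eg\equiv e\bmod q]\,dg=\vol K_1(q)\cdot s_\lambda(\alpha_q)
\]
whenever $\lambda_n\ge0$. Therefore
$\langle\xi,\Phi_c\rangle=c(\pi)\langle\xi,\Phi_1\rangle$, and the first
claim follows from Parseval's identity.

For the second, put $S=\{\infty,\ell,q\}$. By Rankin--Selberg theory
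\cite[\S4]{JS}, $\|\xi\|^2$ equals
\[
\Res_{s=1}L^S(s,\pi\times\widetilde\pi)
\prod_{v\in S}\ \int\limits_{U(\Q_v)\backslash P(\Q_v)}|W_v|^2
\]
times a positive constant depending only on $n$ and $S$. The Langlands
parameter of $\pi_q$ has conductor $q$ and ramified determinant, so it is
the sum of one ramified character and $n-1$ unramified ones. By
\eqref{schur} and Cauchy's identity, the integral at $q$ is
\[
\prod_{i,j<n}(1-\alpha_{q,i}\overline{\alpha_{q,j}}q^{-1})^{-1}
=(1-q^{-1})L(1,\pi_q\times\widetilde\pi_q).
\]
At $\ell$, the local norm, the pairing with $f_\ell$ and the factor
$L(1,\pi_\ell\times\widetilde\pi_\ell)$ are unchanged by a unitary
unramified twist. Now $\|\pr_\pi\Phi_1\|^2$ is the supremum of
$|\langle\xi,\Phi_1\rangle|^2/\|\xi\|^2$, in which only $W_\ell$ varies. It
is thus a constant multiple of
$h(\pi_\infty)/\Res_{s=1}L(s,\pi\times\widetilde\pi)$, as required.
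\end{proof}

\section{the main calculation}\label{mc}
Let $a$ and $b$ be as in Lemma~\ref{spectral}. We insert \eqref{Phi} into
$\langle\Phi_{b^*},\Phi_a\rangle$ and average over right translation by
$K_q$, which fixes $F_a$ and $F_{b^*}$. If $F_{b^*}(v',g)\ne0$ then $v'g_q$
is a primitive vector of $\Z_q^n$, and $K_q$ is transitive on such vectors.
Hence
\begin{equation}\label{geom}
\E_q(ab)=\int_X\sum_{v,v'}\overline{F_a(v,g)}F_{b^*}(v',g)\,
\one[vg_q\equiv v'g_q\bmod q]\,dg.
\end{equation}

Consider first the terms with $v=rv'$ for some $r\in\Q^\times$. The
congruence says that $r\in1+q\Z_q$, and such an $r$ contributes
$\int_YF_{b^*}(g)\overline{F_a(rg)}\,dg$. If $\ord_\ell r\ne0$ this
vanishes, by \eqref{whit} and the support of $f_\ell$. Otherwise
$f_a(rg)=\omega_\sigma(r)f_{a\mathbf E(1/r)}(g)$, and by
Lemma~\ref{parseval} the contribution is
$\overline{\omega_\sigma(r)}\langle ab,\mathbf E(r)\rangle$. This is zero
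unless $r\in\Z$. Accordingly, we define linear forms on $\HH^+$ by
\[
\Delta_q(c)=\sum_{\substack{r\equiv1\bmod q\\\ell\nmid r}}
\overline{\omega_\sigma(r)}\langle c,\mathbf E(r)\rangle,
\qquad\RR_q=\E_q-\Delta_q.
\]
Then $\RR_q(ab)$ is the part of \eqref{geom} with $v\notin\Q v'$. Note that
if $c=\sum_{m>1}c(m)m^{-1/2}$, with $c(m)$ homogeneous of index $m$ and
$\|c(m)\|\ll q^\varepsilon$, then
\begin{equation}\label{diag}
\Delta_q(c)\ll q^\varepsilon\sum_{\substack{r\equiv1\bmod q\\r\ne1}}
|r|^{-n/2}\ll q^{\varepsilon-n/2}.
\end{equation}

\begin{lemma}\label{bilinear}
Let $A,B\ge1$, and let $a\in\HH^+$ have length at most $A$. Let
$b=\sum_mb_m\TT(m)$, where $b_m\in\C$ and $m$ runs through the squarefree
integers in $[B,2B]$ prime to $\ell q$. Then
\begin{equation}\label{typeII}
|\RR_q(ab)|^2\ll B^\varepsilon\Bigl(1+\frac Bq\Bigr)^n\frac A{q^n}
\|a\|^2\|b\|^2.
\end{equation}
There is a constant $c_0>0$, depending only on $n$, $\ell$ and the supports
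of $f_\infty$ and $f_\ell$, such that $\RR_q(ab)=0$ when $AB\le c_0q^n$.
Further, if $A\le Q^{2n}$ then
\begin{equation}\label{average}
\biggl|\sum_{q\in\QQ}\RR_q(a)\biggr|^2\ll\#\QQ\,\frac A{Q^n}\|a\|^2.
\end{equation}
\end{lemma}
\begin{proof}
We begin with the supports. Choose compact sets $\Omega_\ell\subset G^0$
and $\Omega_\infty\subset\{g\in G(\R):|\det g|=1\}$ such that $f_\ell$ and
$f_\infty$ are supported in $U(\Q_\ell)\Omega_\ell$ and
$Z_+U(\R)\Omega_\infty$. Put
$\Omega=\Omega_\infty\times\Omega_\ell\times\prod_{p\ne\ell}K_p$. On $G^1$,
the function $f_{s_\lambda}$ is supported in $U(\A)t\Omega$, where
$t_p=p^{\lambda_p}$ for $p\ne\ell$, $t_\ell=1$, and $t_\infty$ is the
scalar $m(\lambda)^{1/n}$. Fix $j_0$ with
$e\Omega_\ell\subset\ell^{-j_0}\Z_\ell^n$, and for $g\in G^1$ define the
lattice
\[
L_g=\bigl\{v\in\Q^n:vg_\ell\in\ell^{-j_0}\Z_\ell^n
\text{ and }vg_p\in\Z_p^n\text{ for }p\ne\ell\bigr\}.
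\]
Then, for a suitable constant $C$,
\begin{equation}\label{suppa}
F_a(v,g)\ne0\implies v\in L_g\text{ and }\|vg_\infty\|\le CA^{1/n}.
\end{equation}

For $m$ as in the lemma, write $f^m$ and $F^m$ for the functions attached
to $\TT(m)^*$. This is the basis element with $\lambda_p=(0,\ldots,0,-1)$
for $p\mid m$ and $\lambda_p=0$ otherwise. So $f^m$ is supported in
$U(\A)t^m\Omega$, where $t^m$ has components $\diag(1,\ldots,1,p^{-1})$ at
$p\mid m$, $m^{-1/n}$ at infinity, and $1$ elsewhere. Hence
\begin{equation}\label{suppb}
F^m(v',g)\ne0\implies v'\text{ has order }m\text{ in }\Q^n/L_g
\text{ and }\|v'g_\infty\|\ll B^{-1/n}.
\end{equation}
In particular, the $F^m$ have disjoint supports. Also, there is a fixed
$j\ge0$ such that for $g\in\mathcal Dt^m\Omega$,
\begin{equation}\label{coords}
L_g\subset\ell^{-j}\Z^n,\qquad g_q\in K_q,\qquad
\|xg_\infty\|\asymp B^{-1/n}\|x\|\quad\text{for }x\in\R^n.
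\end{equation}

Call $(v,v')$ a \emph{pair} at $g$ if $v$ satisfies the conclusion of
\eqref{suppa}, $v\notin\Q v'$ and $vg_q\equiv v'g_q\bmod q$. Let $\nu(g)$
be the number of $v$ such that $(v,e)$ is a pair at $g$; this is a function
on $Y$. Let $M$ be the maximum, over $v$ and $g$, of the number of $v'$
such that $(v,v')$ is a pair at $g$ and $F_{b^*}(v',g)\ne0$. By
Lemma~\ref{parseval}, $\int_X\sum_v|F_a(v,g)|^2\,dg=\|a\|^2$. Applying the
Cauchy--Schwarz inequality first in $(g,v)$ and then in $v'$, we find that
\begin{equation}\label{cauchy}
|\RR_q(ab)|^2\le\|a\|^2M\sum_m|b_m|^2\int_Y|F^m(g)|^2\nu(g)\,dg.
\end{equation}

We claim that $M\ll(1+B/q)^n$. Fix $v$ and $g$, and suppose that at least
one $v'$ is counted. After translating by $G(\Q)$ we may assume that this
vector is $e$, and that $g\in\mathcal Dt^{m_0}\Omega$ with
$m_0\in[B,2B]$. Let $v'$ be any vector counted, say with $F^m(v',g)\ne0$.
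By \eqref{suppb} and \eqref{coords} we have $mv'\in\ell^{-j}\Z^n$,
$\|v'\|\ll1$ and $v'\equiv v\equiv e\bmod q$. Thus $x=m(v'-e)$ lies in
$q\ell^{-j}\Z^n$ and has norm $O(B)$, which leaves $O((1+B/q)^n)$ choices
for $x$. Given $x$, the condition $me+x\in L_g$ determines $m$ modulo
$m_0$, since $e$ has order $m_0$ in $\Q^n/L_g$. So there are at most two
values of $m$, and each determines $v'$. This proves the claim.

Next we estimate the integral in \eqref{cauchy}. The sum defining $F^m(g)$
has $O(1)$ non-zero terms. Indeed, suppose that $\gamma\in P(\Q)$ and that
$g$ and $\gamma g$ both lie in $\mathcal Dt^m\Omega$. For $p\mid m$ we then
have
\[
\gamma\in U(\Z_p)\,t^m_p\bigl(K_p\cap P(\Q_p)\bigr)(t^m_p)^{-1}\,U(\Z_p)
\subset K_p,
\]
so $\gamma$ lies in a fixed compact subset of $G(\A)$. Hence
$|F^m(g)|^2\ll\sum_\gamma|f^m(\gamma g)|^2$. As $f^m$ has norm $1$,
unfolding gives
\[
\int_Y|F^m(g)|^2\nu(g)\,dg
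\ll\sup_{\kappa\in\Omega}\int_{\mathcal D}\nu(ut^m\kappa)\,du.
\]
Put $R=(AB)^{1/n}/q$. By \eqref{coords}, every $v$ counted by
$\nu(ut^m\kappa)$ has the form
\[
v=e+q\ell^{-j}x,\qquad x\in\Z^n,\qquad\|x\|\ll R,\qquad
(x_1,\ldots,x_{n-1})\ne0.
\]
There is no such $x$ if $R$ is small, which proves the assertion about
vanishing. In general, the condition $v\in L_{ut^m\kappa}$ requires that
\[
v_n+\sum_{i<n}v_i(u_p)_{i,n}\equiv0\bmod p\quad\text{for all }p\mid m.
\]
Unless $p$ divides $x_1,\ldots,x_{n-1}$, this holds on a subset of
$U(\Z_p)$ of measure $1/p$. Sorting the vectors $x$ according to
$d=\gcd(m,x_1,\ldots,x_{n-1})$, we obtain
\[
\int_{\mathcal D}\nu(ut^m\kappa)\,du
\ll\sum_{d\mid m}\frac dm\,R\Bigl(\frac Rd\Bigr)^{n-1}
\ll B^\varepsilon\frac A{q^n}.
\]
Since $\|b\|^2=\sum_m|b_m|^2$, this proves \eqref{typeII}.

For \eqref{average} take $b=1$. As $F_a$ and $F_1$ do not depend on $q$, we
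may keep the sum over $q$ with the sum over $v'$ when applying the
Cauchy--Schwarz inequality. We get \eqref{cauchy} with $\nu$ summed over
$q\in\QQ$, and with $M$ counting the couples $(q,v')$. To bound $M$ we may
assume that $g\in\mathcal D\Omega$. Then there are $O(1)$ choices for $v'$.
For each of them, $\ell^j(v-v')$ is a non-zero integer vector of norm
$O(Q^2)$, so it is divisible by $O(1)$ primes in $\QQ$. Thus $M\ll1$, and
\eqref{average} follows.
\end{proof}

\begin{corollary}\label{mass}
For large $q$ we have $\sum_{\pi\in\F_q}w(\pi)=1$, and
$\sum_{\pi\in\F_q}w(\pi)\cc(\pi)^k\ll_k1$ for every $k\ge1$.
\end{corollary}
\begin{proof}
The first sum is $\E_q(1)=\Delta_q(1)=1$. Let $Z$ be in the center of the
enveloping algebra of $G(\R)$, acting on $\pi_\infty$ by the scalar
$Z(\pi)$. The function $Zf_\infty$ has the same invariance as $f_\infty$
and no larger support. Using it in place of $f_\infty$ changes $\Phi_1$ to
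$Z\Phi_1$, so the same computation gives
$\sum_\pi w(\pi)|Z(\pi)|^2=\|Zf_\infty\|^2$. Every symmetric polynomial in
the $\mu_j$ is of the form $Z(\pi)$, and the roots of a monic polynomial
are bounded by $1$ plus the largest absolute value of its coefficients.
The second assertion follows.
\end{proof}

Put $N=Q^\theta$ and
\[
\mathbf S=\sum_{m\le N}\frac{\boldsymbol\Lambda(m)}{\sqrt m}
\widehat\phi\!\left(\frac{\log m}{\log Q}\right)\in\HH^+.
\]
By \eqref{explicit} and Corollary~\ref{mass},
\begin{equation}\label{reduction}
\sum_{\pi\in\F_q}w(\pi)D(\pi,\phi)
=\int_\R\phi(x)\,dx-\frac{2\Re\E_q(\mathbf S)}{\log Q}
+O\!\left(\frac1{\log Q}\right).
\end{equation}
If $\theta<n$ and $Q$ is large, then both $\Delta_q(\mathbf S)$ and
$\RR_q(\mathbf S)$ vanish. In general,
$\|\boldsymbol\Lambda(p^k)\|\le n\log p$, so $\|\mathbf S\|\ll\log Q$. For
$\theta<n+1$, the bounds \eqref{diag} and \eqref{average} give
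\[
\frac1{\#\QQ}\sum_{q\in\QQ}\E_q(\mathbf S)
\ll Q^\varepsilon\bigl(Q^{-n/2}+Q^{(\theta-n-1)/2}\bigr).
\]
This proves part (2) of Theorem~\ref{main}.

For part (1) we need one more estimate. Put
\[
y=q^{n/(2n-1)},\quad\text{so that}\quad
y^{2n-1}=q^n\quad\text{and}\quad q^{\theta_n}=yq^n.
\]
Write $p^+(m)$ and $p^-(m)$ for the largest and smallest prime factors of
$m$, with $p^+(1)=1$. All indices below are prime to $\ell$.

\begin{lemma}\label{friable}
Let $c(m)\in\HH^+$ be homogeneous of index $m$, with
$\|c(m)\|\ll_\varepsilon m^\varepsilon$ and $c(mm')=c(m)c(m')$ for coprime
$m$ and $m'$. Then for $N\le q^{\theta_n}$,
\[
\RR_q\Biggl(\sum_{\substack{m\le N\\p^+(m)\le y^2}}\frac{c(m)}{\sqrt m}\Biggr)
\ll q^\varepsilon\Bigl(\bigl(N/q^{\theta_n}\bigr)^{\frac12}+q^{-\frac14}\Bigr).
\]
\end{lemma}
\begin{proof}
Let $m^\circ$ be the product of the primes $p\ne q$ that divide $m$ exactly
once. Then $m/m^\circ$ is squarefull or $q$ times a squarefull number. So a
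dyadic range $m\asymp K\le N$ contains $O((Ky)^{1/2})$ integers with
$m^\circ\le y$, and the corresponding part of the sum has squared norm
$O(q^\varepsilon(y/K)^{1/2})$. By \eqref{typeII} with $b=1$, the square of
its contribution is
\[
\ll q^\varepsilon(Ky)^{\frac12}q^{-n}\le q^\varepsilon yq^{-\frac n2}
\le q^{\varepsilon-\frac12}.
\]

Suppose now that $m^\circ>y$. Multiply together the prime factors of
$m^\circ$, starting from the largest, until the product $m_1$ exceeds $y$,
and put $m_2=m/m_1$. This gives a bijection from the remaining $m$ to the
couples $(m_1,m_2)$, free of prime factors larger than $y^2$, for which
$m_1$ is squarefree and prime to $q$, $y<m_1\le yp^-(m_1)$, and
\begin{equation}\label{joint}
\gcd(m_1,m_2)=1,\qquad p^+(m_2^\circ)<p^-(m_1),\qquad m_1\le N/m_2.
\end{equation}
We have $m_1\le y^2$: this is clear if $m_1$ is prime, and otherwise
$p^-(m_1)\le m_1/p^-(m_1)\le y$. Moreover, $c(m)=c(m_1)c(m_2)$, and
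homogeneity forces $c(m_1)=\beta(m_1)\TT(m_1)$ for a scalar
$\beta(m_1)\ll q^\varepsilon$.

Restrict $m_1$ to $(B,2B]$, where $y\le B\le y^2$. Consider the matrix with
entries $\RR_q(\TT(m_1)c(m_2))$, indexed by these $m_1$ and by
$m_2\le N/B$. The $c(m_2)$ are orthogonal, so by \eqref{typeII} the square
of its operator norm is
\[
\ll q^\varepsilon\Bigl(1+\frac Bq\Bigr)^n\frac N{Bq^n}
\ll q^\varepsilon\Bigl(\frac1y+\frac{y^{2n-2}}{q^n}\Bigr)\frac N{q^n}
\ll q^\varepsilon\frac N{q^{\theta_n}}.
\]
Deleting the entries that violate \eqref{joint} multiplies the norm by
$O(q^\varepsilon)$ at most. For the first condition, write its indicator
function as $\sum_d\mu(d)\one[d\mid m_1]\one[d\mid m_2]$, and apply the
Cauchy--Schwarz inequality in $d$ and the divisor bound. Each of the other
two has the form $k_1<k_2$, where $k_i$ is a positive integer depending
only on $m_i$ and $k_2\le N+1$. Its indicator function is
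\[
\int_0^1e^{2\pi i(k_2-k_1)t}\sum_{1\le k\le N}e^{-2\pi ikt}\,dt,
\]
and the inner sum has $L^1$-norm $O(\log q)$. The sum to be estimated is
the value of the resulting bilinear form at vectors with entries
$O(q^\varepsilon m_1^{-1/2})$ and $O(m_2^{-1/2})$. These have norm
$O(q^\varepsilon)$, and summing over dyadic $B$ completes the proof.
\end{proof}

It remains to express $\mathbf S$ by such sums when $\theta<\theta_n$. Fix
a smooth function $V$ on $[0,\infty)$ that equals $1$ on $[0,\frac12]$ and
vanishes on $[1,\infty)$. For a formal Dirichlet series $\mathbf D$, let
$\mathbf D^\flat$ be obtained by multiplying its $k$th coefficient by
$V(k/y^2)$. Put $\mathbf M=(\LL^{-1})^\flat$. The coefficients of
$1-\LL\mathbf M$ vanish for $k\le y^2/2$, and $(y^2/2)^{n+1}>N$. Expanding
$(1-\LL\mathbf M)^{n+1}$ as in \cite{HB}, we see that $-\LL'/\LL$ has the
same coefficients up to $N$ as
\begin{equation}\label{HB}
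\sum_{j=1}^{n+1}(-1)^j\binom{n+1}j\LL'\,\LL^{j-1}\,\mathbf M^j.
\end{equation}
Replace $\LL'$ and $\LL$ in \eqref{HB} by $(\LL')^\flat$ and $\LL^\flat$,
and let $\mathbf S^\flat$ be defined like $\mathbf S$, with the
coefficients of the new series in place of $\boldsymbol\Lambda(m)$.

Making these replacements one factor at a time, and using
$|\alpha_{p,i}|\le p^{1/2}$, we find that
$\mathbf S(\pi)-\mathbf S^\flat(\pi)$ is a linear combination, with
coefficients of total size $q^{O(1)}$, of sums
\[
\sum_k\frac{a_\pi(k)(\log k)^i}{\sqrt k}
\Bigl(1-V\Bigl(\frac k{y^2}\Bigr)\Bigr)
\widehat\phi\!\left(\frac{\log rk}{\log Q}\right),
\qquad i\in\{0,1\},\quad r\le N.
\]
Split each of these by a smooth dyadic partition of unity. Only lengths
$K\gg y^2=q^{1+1/(2n-1)}$ occur, so \eqref{smooth} saves any desired power
of $q$ at the cost of a power of $\cc(\pi)$. By Corollary~\ref{mass},
\[
\E_q(\mathbf S)=\E_q(\mathbf S^\flat)+O(q^{-1}).
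\]
As functions on the product of unitary groups, the $k$th coefficients of
$\LL$ and $\LL^{-1}$ are bounded by the divisor function $d_n(k)$. Since
$\LL'$ has no constant term, \eqref{diag} applies and gives
$\Delta_q(\mathbf S^\flat)\ll q^{-1}$.

Only indices with $m\le N$ and $p^+(m)\le y^2$ occur in $\mathbf S^\flat$,
so we may impose these conditions before separating variables. On
$u\ge0$, each of the functions $V(e^u/y^2)$, $uV(e^u/y^2)$ and
$\widehat\phi(u/\log Q)$ agrees with some $g\in C_c^\infty(\R)$ satisfying
$\|g\|_1+\|g''\|_1\ll\log^2q$. It therefore equals
$\int_\R e^{itu}\rho(t)\,dt$ with $\|\rho\|_1\ll\log^2q$. Inserting these
formulas shows that $\mathbf S^\flat$ is an integral, against a measure of
total variation $(\log q)^{O(1)}$, of sums as in Lemma~\ref{friable}, with
\[
\sum_m\frac{c(m)}{m^s}=\prod_{k=1}^j\frac{\LL(s-it_k)}{\LL(s-it_k')},
\qquad j\le n+1,\quad t_k,t_k'\in\R.
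\]
These coefficients are multiplicative and satisfy
$\|c(m)\|\le d_{2nj}(m)$, uniformly in the $t_k$ and $t_k'$. We conclude
that
\[
\E_q(\mathbf S)\ll q^\varepsilon
\bigl(q^{(\theta-\theta_n)/2}+q^{-1/4}\bigr).
\]
By \eqref{reduction}, this gives part (1) and completes the proof of
Theorem~\ref{main}.

\end{document}
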